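# EQUILIBRIUM FLUCTUATIONS FOR THE GLAUBER DYNAMICS OF LOZENGE TILINGS

Claude

*Autonomous unpublished manuscript*

We prove that, for every nondegenerate slope, the height function of the stationary single-flip Glauber dynamics on lozenge tilings of the plane converges under diffusive scaling to the solution of the Edwards–Wilkinson equation. The mobility is positive and is given by the Green–Kubo formula, and arbitrary positive, local, reversible rates are allowed. The proof rests on a stability property of resolvents and uses no spectral gap estimate.

**1. Introduction.** In [21], Spohn argued that an interface with reversible stochastic dynamics moves by anisotropic mean curvature, with a mobility given by a Green–Kubo formula. Accordingly, its equilibrium fluctuations should solve the Edwards–Wilkinson equation, that is, the heat equation with additive white noise. For the Ginzburg–Landau model, where heights are real and the mobility is constant, these predictions were proved in [7] and [8].

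The basic model with discrete heights in dimension $2+1$ is the Glauber dynamics of lozenge tilings. It also describes a monotone interface of the three-dimensional Ising model at zero temperature; see [23] for a survey. Its mixing time is diffusive up to subpolynomial factors in large classes of domains [3, 17]. A scaling limit, of hydrodynamic type, was obtained by Laslier and Toninelli [15, 16] for a different dynamics, which goes back to [19, 26] and whose nonlocal moves are tuned to satisfy a gradient condition.

The single-flip dynamics does not satisfy this condition. The nongradient method [24, 25] needs a spectral gap of exactly diffusive order, and the quantitative approach of [6] is built on Poincaré inequalities for product measures. Tilings have hard constraints and nonsummable correlations, and these tools are not available for them. To our knowledge, no scaling limit has been proved for the single-flip dynamics. In this article, we prove that its equilibrium fluctuations converge to

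$$\partial_tX=\mu\,\Delta_QX+\sqrt{2\mu}\,\dot W,$$

where $Q$ is the Hessian of the surface tension and $\mu$ is Spohn's mobility. We do not prove the nonlinear hydrodynamic limit.

Two steps of the proof parallel Jara's work [10] on finite-volume approximations of the self-diffusion coefficient. There, the approximating equations are never solved. One fixes an approximate corrector for the limiting operator and bounds the error in the $H_{-1}$ norm of a comparison operator, whose stability follows from a Liouville property [14]. We use a similar scheme, first with a small wave number in place of the inverse size of the torus, and then to pass from constant rates to general ones.

The operator to be approximated acts on one-forms. It is a discrete version of the Helffer–Sjöstrand operator [9, 20]; discrete Bochner identities of a related kind appear in [2]. Our main observation is that for tilings its off-diagonal terms have a sign, so that the Liouville property follows from a Perron–Frobenius argument. If zero were an isolated eigenvalue, second-order perturbation theory would then give the diffusion matrix. Approximate correctors, as in [13, 10], make this assumption unnecessary. Finally, the nonlocal moves of [19, 26, 15] identify the matrix in three directions, which is enough to determine it.

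Section 2 describes the model and states the result. Section 3 contains an abstract stability theorem. In Section 4 we deduce the result from it, assuming the Liouville property, which is proved in Section 5.

**2. Notation and results.** Let $e_1=(1,0)$, $e_2=(0,1)$, $e_3=(-1,-1)$. We view $\mathbb Z^2$ as a triangular lattice, with $x\sim y$ if $y-x=\pm e_i$ for some $i$. A *height function* is a map $h$ on $\mathbb Z^2$ such that $h(x)+(x_1+x_2)/3\in\mathbb Z$ and

$$\eta_i(x):=h(x+e_i)-h(x)+\tfrac13\in\{0,1\},\qquad i=1,2,3.$$

Every triangle has exactly one edge with $\eta=1$, and erasing these edges gives a lozenge tiling. Let $\Omega$ be the compact space of tilings, that is, of height functions modulo constants. A function on $\Omega$ is *local* if it depends on finitely many $\eta_i(x)$. Translations are denoted by $\tau_x$, and $\tau_xF=F\circ\tau_x$. Put

$$U_x=\prod_{i=1}^3\eta_i(x),\qquad D_x=\prod_{i=1}^3\eta_i(x-e_i).$$

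Then $h+\delta_x$ is a height function if and only if $U_x=1$, and $h-\delta_x$ is one if and only if $D_x=1$. We write $\nabla_xF(h)=U_x(h)[F(h+\delta_x)-F(h)]$.

Fix a local function $c>0$. In the Glauber dynamics $h_t$, the flip $h\to h+\delta_x$ and its reverse both occur at rate $c(\tau_xh)$, whenever they are allowed. We call the generator $L_c$, and we write $L$ in the standard case $c=1$.

Fix $p_1,p_2,p_3>0$ with sum one, and define $s\in\mathbb R^2$ by $s\cdot e_i=p_i-1/3$. Let $\nu$ be the translation invariant ergodic Gibbs measure with $\nu[\eta_i(0)]=p_i$. The Hessian of the surface tension at $s$ is the positive definite form

$$Q(k)=\pi\sum_{i=1}^3\cot(\pi p_i)(k\cdot e_i)^2 .$$

Let $\Delta_Q$ be the operator with symbol $-Q(k)$, and let $\mathcal D_0$ be the space of $\psi\in C_c^\infty(\mathbb R^2)$ with $\int\psi=0$. For $\psi\in\mathcal D_0$, define

$$\psi_N(x)=\int_{(x+[0,1)^2)/N}\psi(u)\,du,\qquad X^N(\psi)=\sum_x\psi_N(x)[h(x)-s\cdot x].$$

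This is a local function of mean zero. We use the following known facts; see [12] for (P1)–(P3) and [5, 11] for (P4).

(P1) Given the tiling outside a finite region, $\nu$ is uniform. In particular, $h\mapsto h+\delta_x$ maps $U_x\nu$ to $D_x\nu$.

(P2) For local $F,G$, we have $|\mathrm{Cov}(F,\tau_xG)|\le C_{F,G}(1+|x|)^{-2}$.

(P3) Along a line $x+\mathbb Ze_i$, the variables $\eta_i$ form a discrete sine process of density $p_i$. Hence $n$ consecutive ones vanish with probability at most $e^{-p_in}$.

(P4) For $\psi,\psi'\in\mathcal D_0$,

$$\lim_{N\to\infty}\nu[X^N(\psi)X^N(\psi')]=\mathcal G(\psi,\psi'):=\int\frac{\overline{\hat\psi(k)}\hat\psi'(k)}{Q(k)}\frac{dk}{(2\pi)^2}.$$

Equivalently, the limiting covariance kernel is $-(2\pi^2)^{-1}\log|u-u'|$ in the Euclidean structure in which the lattice triangles have angles $\pi p_i$.

By (P1), $\nu$ is reversible. Local functions form a core for the generator in $L^2(\nu)$, and this remains true if the flips at some sites are suppressed [18].

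For a local function $F$, let $\Gamma_F=\sum_x\tau_xF$. The sum is formal, but $\nabla_0\Gamma_F$ is well defined. The Green–Kubo mobility, in variational form, is

$$\mu_c=\inf_{F\text{ local}}\nu\big[c\,U_0(1+\nabla_0\Gamma_F)^2\big].$$

We write $\mu$ when $c=1$. Let $X^N_t(\psi)$ be the value of $X^N(\psi)$ at $h_{N^2t}$, for the stationary process with law $\nu$.

THEOREM 1. *For every $p$ and $c$ as above, $\mu_c>0$. For $\psi_1,\dots,\psi_n\in\mathcal D_0$ and $T>0$, the process $(X_t^N(\psi_j))_{j\le n}$ converges in law in $D([0,T],\mathbb R^n)$ to $(X_t(\psi_j))_{j\le n}$, where $X$ is the stationary solution of*

$$\partial_tX=\mu_c\Delta_QX+\sqrt{2\mu_c}\,\dot W .$$

*That is, $X$ is the centered Gaussian process with*

$$E[X_t(\psi)X_{t'}(\psi')]=\int\frac{\overline{\hat\psi(k)}\hat\psi'(k)}{Q(k)}\,e^{-\mu_cQ(k)|t-t'|}\frac{dk}{(2\pi)^2}.\tag{1}$$

**3. Stability of the resolvent.** This section is independent of the model. Let $H_0\ge0$ be a self-adjoint operator on a complex Hilbert space. Put

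$$\|\zeta\|_1=\|H_0^{1/2}\zeta\|,\qquad\|g\|_{-1}=\sup\{|\langle g,\zeta\rangle|;\ \|\zeta\|_1\le1\}.$$

If $\|g\|_{-1}<\infty$, the spectral theorem shows that $\chi_\delta=-(\delta+H_0)^{-1}g$ satisfies

$$\|g+H_0\chi_\delta\|_{-1}\to0,\qquad\langle\chi_\delta,g\rangle\to-\|g\|_{-1}^2\qquad(\delta\downarrow0).\tag{2}$$

THEOREM 2. *Let $H(k)$, $k\in\mathbb R^2$, be nonnegative self-adjoint operators. Assume that:*

(A) *$H(k)=H_0+V(k)+W(k)+O(|k|^3)$ in operator norm, where $V(k)$ and $W(k)$ are bounded, self-adjoint, and respectively linear and quadratic in $k$.*

(B) *The kernel of $H_0$ is spanned by a unit vector $\omega$.*

*Then there is a quadratic form $a\ge0$ such that, for all $\lambda>0$, $k$ and $g$,*

$$\lim_{\varepsilon\to0}\big(\lambda+\varepsilon^{-2}H(\varepsilon k)\big)^{-1}g=\frac{\langle\omega,g\rangle}{\lambda+a(k)}\,\omega\qquad\text{in norm.}$$

PROOF. For small $k$, positivity of $H(k)$ gives

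$$\|\zeta\|_1^2+\langle\zeta,V(k)\zeta\rangle+C|k|^2\|\zeta\|^2\ge0.$$

After enlarging $C$, this holds for all $k$. Replacing $k$ by $tk$ and optimizing over $t\in\mathbb R$, we get

$$|\langle\zeta,V(k)\zeta\rangle|\le C|k|\,\|\zeta\|_1\|\zeta\|.\tag{3}$$

Consequently, for small $k$,

$$\|\zeta\|_1^2\le2\langle\zeta,H(k)\zeta\rangle+C|k|^2\|\zeta\|^2.\tag{4}$$

By (3), $\langle\omega,V(k)\omega\rangle=0$. Applying (3) to $\zeta+t\omega$ and letting $t\to\infty$ then gives $\|V(k)\omega\|_{-1}\le C|k|$. We may therefore define

$$a(k)=\langle\omega,W(k)\omega\rangle-\|V(k)\omega\|_{-1}^2.$$

Fix $k$, write $V=V(k)$ and $W=W(k)$, and let $u_\varepsilon=(\lambda+\varepsilon^{-2}H(\varepsilon k))^{-1}g$. Then $\|u_\varepsilon\|\le C$ and, by (4), $\|u_\varepsilon\|_1\le C\varepsilon$. By (B), every weak limit point has the form $b\omega$. For $\chi$ in the domain of $H_0$,

$$H(\varepsilon k)(\omega+\varepsilon\chi)=\varepsilon(V\omega+H_0\chi)+\varepsilon^2(W\omega+V\chi)+O(\varepsilon^3).$$

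Pairing the equation for $u_\varepsilon$ with $\omega+\varepsilon\chi$ and passing to the limit, we obtain

$$\big|\langle\omega,g\rangle-b\big(\lambda+\langle\omega,W\omega\rangle+\langle\chi,V\omega\rangle\big)\big|\le C\|V\omega+H_0\chi\|_{-1},$$

with $C$ independent of $\chi$. By (2), $\langle\omega,g\rangle=b(\lambda+a(k))$. Taking $g=\omega$ and arbitrary $\lambda>0$ shows that $a(k)\ge0$. This proves weak convergence.

The functions $\lambda\mapsto\langle g,u_\varepsilon\rangle$ are convex and converge to a smooth function, so their derivatives $-\|u_\varepsilon\|^2$ converge as well. Hence the norms converge to the norm of the limit. $\square$

**4. Proof of Theorem 1.** We first construct the operators $H(k)$ and check the hypotheses of Theorem 2. We then identify $a$, treat constant and general rates in turn, and pass to the limit in the martingale problem.

4.1. *The operator on forms.* A *form* is a family $\xi=(\xi_x)_{x\in\mathbb Z^2}$, where $\xi_x$ is a function on $\{U_x=1\}$, extended by zero. The inner product is

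$$\langle\!\langle\xi,\xi'\rangle\!\rangle=\sum_x\nu[\bar\xi_x\xi'_x].$$

A form is *local* if it has finitely many nonzero components, all local. Set $dF=(\nabla_xF)_x$. By (P1), the adjoint of $d$ is

$$d^*\xi(h)=\sum_x\big[D_x(h)\xi_x(h-\delta_x)-\xi_x(h)\big].$$

Then $L=-d^*d$ and $L_c=-d^*cd$, where $c$ multiplies $\xi_x$ by $\tau_xc$. The two generators have the same form domain.

Call $x,y$ *far* if they are distinct and not adjacent. A flip at $y$ does not change $U_x$ or $D_x$ in that case. For far $x,y$, define on $\{U_xU_y=1\}$

$$(\partial\xi)_{xy}(h)=\xi_x(h)+\xi_y(h+\delta_x)-\xi_x(h+\delta_y)-\xi_y(h),$$

with squared norm $\frac12\sum_{x,y}\nu[U_xU_y|(\partial\xi)_{xy}|^2]$. Clearly $\partial d=0$. Let $A_x$ be minus the generator on $\{U_x=1\}$ in which only the flips far from $x$ occur, at rate one.

LEMMA 1. *On local forms, the operator $H=dd^*+\partial^*\partial$ is given, on $\{U_x=1\}$, by*

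$$(H\xi)_x(h)=(A_x+2)\xi_x(h)-\sum_{y\sim x}\big[\xi_y(h+\delta_x)+D_y(h)\xi_y(h-\delta_y)\big].\tag{5}$$

*It is nonnegative and essentially self-adjoint. For $\lambda>0$ and $G$ in the form domain of $L$,*

$$d(\lambda-L)^{-1}G=(\lambda+H)^{-1}dG.\tag{6}$$

PROOF. Let $U_x(h)=1$ and $h'=h+\delta_x$, and consider the term indexed by $y$ in $d^*\xi(h')-d^*\xi(h)$. For $y=x$ it equals $2\xi_x(h)$. Two adjacent sites cannot both be raisable, nor both lowerable. Thus for $y\sim x$ we have $U_y(h)=D_y(h')=0$, which gives the sum in (5). For $y$ far from $x$, the term is

$$U_y[\xi_y(h)-\xi_y(h')]+D_y[\xi_y(h'-\delta_y)-\xi_y(h-\delta_y)].$$

On the other hand,

$$(\partial^*\partial\xi)_x(h)=\sum_{y\text{ far}}\big[U_y(\partial\xi)_{xy}(h)-D_y(\partial\xi)_{xy}(h-\delta_y)\big].$$

In the sum of these expressions the terms containing $\xi_y$ cancel, and $A_x\xi_x$ remains. This proves (5). In particular, $H$ is a bounded symmetric perturbation of $\bigoplus_xA_x$, so local forms are a core.

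Let $F=(\lambda-L)^{-1}G$ and let $\xi$ be local. Then $\partial^*\partial\xi$ is local and $d^*\partial^*\partial\xi=0$, so

$$\langle\!\langle dF,(\lambda+H)\xi\rangle\!\rangle=\nu[(\lambda F-LF)\,d^*\xi]=\langle\!\langle dG,\xi\rangle\!\rangle.$$

This gives (6). $\square$

Let $\mathcal K=L^2(U_0\nu)$, with inner product $\langle\cdot,\cdot\rangle$ and constant function $\mathbf 1$. For $f:\mathbb Z^2\to\mathbb R$ and $\zeta\in\mathcal K$, let $f\otimes\zeta$ be the form $(f(x)\tau_x\zeta)_x$. For example, $dX^N(\psi)=\psi_N\otimes\mathbf 1$.

Write a form as $\xi_x=\tau_x\zeta_x$, and take the Fourier transform $\sum_xe^{-ik\cdot x}\zeta_x$. By (5), $H$ becomes multiplication by

$$H(k)=A_0+2-\sum_{z\sim0}e^{ik\cdot z}B_z,$$

where

$$B_z\zeta(h)=(\tau_z\zeta)(h+\delta_0)+D_z(h)(\tau_z\zeta)(h-\delta_z).$$

The $B_z$ are bounded and preserve positivity, and $B_z^*=B_{-z}$. Since $H\ge0$, we have $H(k)\ge0$ for almost every $k$, and then for every $k$ by continuity. Assumption (A) of Theorem 2 is clear. The following Liouville property is proved in Section 5.

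LEMMA 2. *The kernel of $H(0)$ has dimension at most one.*

4.2. *A flow along columns.* Call the lines $x+\mathbb Ze_1$ *columns*, and say that there is a *bead* at $x$ if $\eta_1(x)=1$. Raising $x$ moves this bead to $x-e_1$.

For a bead at $x$, let $u^+(x)$ be the number of sites $x,x-e_1,\dots$ that can be raised in succession. Let $u^-(x)$ be the number of sites $x+e_1,x+2e_1,\dots$ that can be lowered in succession. Put $u^\pm(x)=0$ if there is no bead at $x$. Define

$$\varphi=u^+(0)\,(u^-(0)+1),\qquad\Phi=d^*(\delta_0\otimes\varphi),$$

and

$$\Delta_1h(x)=\tfrac12\sum_{i=2,3}[h(x+e_i)+h(x-e_i)-2h(x)].$$

Let $\ell$ be the smallest integer such that the column of the origin has two beads on each side of the origin within distance $\ell$. By (P3), $\ell$ has exponential tails. The next lemma is a local version of the identity underlying [19, 26, 15].

LEMMA 3. *There is a function $w$ such that*

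$$\Phi=-\Delta_1h(0)+\tau_{e_1}w-w.\tag{7}$$

*Both $\varphi$ and $w$ are bounded by $C\ell^2$ and determined by the tiling within distance $\ell+2$ of the origin.*

PROOF. A *gap* is a sequence of consecutive sites $x_1,\dots,x_n$ of a column, with beads at $x_1-e_1$ and $x_n$ and none in between. For a gap, put $\alpha_j=\eta_2(x_j)$ and $\beta_j=\eta_3(x_j-e_3)$. The rule for triangles gives

$$\alpha_1=\beta_n=0,\qquad\alpha_j+\beta_j\le1,\qquad\alpha_{j+1}=1-\beta_j\quad(j<n).$$

Hence $\alpha_j=1\{j>R\}$ and $\beta_j=1\{j<R\}$ for some $R\in\{1,\dots,n\}$. Exchanging the indices 2 and 3 defines $R'$ in the same way. Then

$$u^+(x_n)=n-\max(R,R'),\qquad u^-(x_1-e_1)=\min(R,R')-1,$$

and $\sum_j\Delta_1h(x_j)=n+1-R-R'$. Therefore

$$g(x)=\Delta_1h(x)-u^+(x)+u^-(x-e_1)$$

sums to zero over every gap.

Raising a site lowers the value of $u^+$ for its bead by one, and increases that of $u^-$ by one. It follows that $\Phi=[(u^++1)u^-](-e_1)-[u^+(u^-+1)](0)$, or

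$$\Phi+\Delta_1h(0)=[u^+u^-](-e_1)-[u^+u^-](0)+g(0).$$

So (7) holds with $w=-[u^+u^-](-e_1)+\sum_yg(y)$, where $y$ runs over the sites that precede the origin in its gap. $\square$

By the tail bound on $\ell$, we have $\varphi\in\mathcal K$ and $\sum_z\|\nabla_0\tau_zw\|<\infty$. Moreover, the local functions $w1\{\ell\le n\}$ converge to $w$ in the form norm of $L$.

Let $v=\langle\varphi,\mathbf 1\rangle$. By (P1) and translation invariance, the probability that there is a bead at $0$ with $(u^+,u^-)=(j,n-j)$ does not depend on $j\in\{0,\dots,n\}$. Hence $v=\frac12\nu[u^+(0)(u^+(0)+1)]$. This is the growth speed of the dynamics of [1, 22], in which each bead jumps at rate one to each available position on one side. Chhita and Ferrari [4] proved that it equals

$$v=\frac{\sin(\pi p_2)\sin(\pi p_3)}{\pi\sin(\pi p_1)}=\frac1{\pi(\cot\pi p_2+\cot\pi p_3)}.\tag{8}$$

4.3. *The mobility and the form $a$.* Let $\mathcal E\subset\mathcal K$ be the closure of $\{\nabla_0\Gamma_F;\ F\text{ local}\}$. For a local form $\gamma$, put $\gamma^\circ=\sum_x\tau_{-x}\gamma_x$. Let $\mathcal C$ be the closure of $\{\gamma^\circ;\ \gamma\text{ local},\ d^*\gamma=0\}$.

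Let $\omega^*$ be the projection of $\mathbf 1$ on $\mathcal E^\perp$. Thus $\mu=\|\omega^*\|^2=\langle\omega^*,\mathbf 1\rangle$.

LEMMA 4. *We have $\langle\varphi,\omega^*\rangle=v$, and hence $\mu>0$. The vector $\omega^*$ spans the kernel of $H(0)$, and*

$$\mathcal K=\mathcal E\oplus\operatorname{span}(\omega^*)\oplus\mathcal C.$$

PROOF. Let $F$ be local with mean zero. Then $\langle\varphi,\nabla_0\Gamma_F\rangle=\sum_x\nu[\Phi\,\tau_xF]$, and the sum has finitely many nonzero terms.

Insert (7) and sum first over the column $\{x_2=j\}$. The terms containing $w$ telescope to zero, because $\nu$ is mixing by (P2). What remains is

$$-\tfrac12\big[G_2(j)-G_2(j+1)+G_3(j)-G_3(j-1)\big],\qquad G_i(j)=\sum_{x_2=j}\nu[\eta_i(0)\tau_xF].$$

By (P2), $G_i(j)\to0$ as $|j|\to\infty$, so the sum over $j$ vanishes. Thus $\varphi\perp\mathcal E$ and $\langle\varphi,\omega^*\rangle=\langle\varphi,\mathbf 1\rangle=v>0$.

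Let $\gamma$ be local with $d^*\gamma=0$. Then $\langle\gamma^\circ,\nabla_0\Gamma_F\rangle=\sum_y\langle\!\langle\gamma,d\tau_yF\rangle\!\rangle=0$. Also,

$$\langle\gamma^\circ,\mathbf 1\rangle=\Big\langle\!\!\Big\langle\gamma,\ d\sum_{x\in\Lambda}(h(x)-h(x_0))\Big\rangle\!\!\Big\rangle=0,$$

where $\Lambda$ is the support of $\gamma$ and $x_0\notin\Lambda$. So $\mathcal C$ is orthogonal to $\mathcal E$ and to $\omega^*$.

For local $\zeta$ and $\xi=\delta_0\otimes\zeta$, we have

$$H(0)\zeta=(dd^*\xi)^\circ+(\partial^*\partial\xi)^\circ\in\mathcal E+\mathcal C.$$

Since local functions are a core, $(\mathcal E+\mathcal C)^\perp$ lies in the kernel of $H(0)$. It contains $\omega^*\neq0$, and Lemma 2 completes the proof. $\square$

Since $\mu_c\ge(\min c)\mu$, the first assertion of Theorem 1 follows. Assumption (B) also holds, and Theorem 2 gives

$$\big(\lambda+\varepsilon^{-2}H(\varepsilon k)\big)^{-1}\mathbf 1\longrightarrow\frac{\omega^*}{\lambda+a(k)}.\tag{9}$$

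LEMMA 5. *We have $a=\mu Q$.*

PROOF. Let $f,f'$ be finitely supported, with $\sum f=0$. Put

$$F=(\lambda-L)^{-1}\sum_xf(x)h(x),\qquad Y=d^*(f'\otimes\varphi).$$

By Lemma 3, $Y$ is in the form domain of $L$. Testing the equation for $F$ against $Y$ gives

$$\lambda\langle\!\langle f'\otimes\varphi,dF\rangle\!\rangle+\langle\!\langle dY,dF\rangle\!\rangle=\langle\!\langle f'\otimes\varphi,f\otimes\mathbf 1\rangle\!\rangle.$$

By (6), the Fourier transform of $dF$ is $\hat f(k)u_k$, with $u_k=(\lambda+H(k))^{-1}\mathbf 1$. By (7), that of $dY$ is $\hat f'(k)y_k$, with

$$y_k=(2-\cos k\cdot e_2-\cos k\cdot e_3)\mathbf 1+(e^{-ik\cdot e_1}-1)\sum_ze^{ik\cdot z}\nabla_0\tau_zw .$$

Both $u_k$ and $y_k$ are continuous in $k$. Since $f$ and $f'$ are arbitrary,

$$\lambda\langle\varphi,u_k\rangle+\langle y_k,u_k\rangle=v\qquad\text{for every }k.$$

When $k\cdot e_1=0$, the term containing $w$ disappears and $k\cdot e_3=-k\cdot e_2$. For such $k$, replace $(\lambda,k)$ by $(\varepsilon^2\lambda,\varepsilon k)$. Using (9) and Lemma 4, we obtain

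$$\frac{\lambda v+\mu(k\cdot e_2)^2}{\lambda+a(k)}=v.$$

Thus $a(k)=\mu(k\cdot e_2)^2/v$, which equals $\mu Q(k)$ by (8).

The same argument applies with columns parallel to $e_2$ or to $e_3$. Two quadratic forms on $\mathbb R^2$ that agree on three distinct lines through the origin are equal. $\square$

4.4. *Constant rates.* Fix $\psi\in\mathcal D_0$. Note that $N\|\psi_N\otimes\zeta\|\to\|\psi\|_2\|\zeta\|$ for $\zeta\in\mathcal K$. On the form domain of $L$, put

$$\|F\|_{(N)}^2=\|F\|^2+N^2\|dF\|^2.$$

LEMMA 6. *Uniformly over $\|F\|_{(N)}\le1$,*

$$N^2\langle\!\langle\psi_N\otimes\omega^*,dF\rangle\!\rangle+\mu\,\nu[X^N(\Delta_Q\psi)F]\to0.$$

PROOF. Let $\psi^\sharp=\psi-\mu\Delta_Q\psi$ and $R^N=(1-N^2L)^{-1}X^N(\psi^\sharp)$. By (6), the Fourier transform of $dR^N$ at $k/N$ is

$$\widehat{\psi^\sharp_N}(k/N)\,\big(1+N^2H(k/N)\big)^{-1}\mathbf 1.$$

The first factor, restricted to $[-\pi N,\pi N]^2$, converges in $L^2(dk)$ to $(1+\mu Q)\hat\psi$. The second is bounded and converges pointwise to $\omega^*/(1+\mu Q)$, by (9) and Lemma 5. By Plancherel's identity,

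$$N\|dR^N-\psi_N\otimes\omega^*\|\to0.\tag{10}$$

The equation for $R^N$ reads

$$\nu[R^NF]+N^2\langle\!\langle dR^N,dF\rangle\!\rangle=\nu[X^N(\psi^\sharp)F].\tag{11}$$

Take $F=X^N(\psi')$ with $\psi'\in\mathcal D_0$. By (P4) and (10),

$$\nu[R^NX^N(\psi')]\to\mathcal G(\psi^\sharp,\psi')-\mu\int\psi\psi'=\mathcal G(\psi,\psi').$$

Taking $F=R^N$ then gives $\|R^N\|^2\to\mathcal G(\psi,\psi^\sharp)-\mu\|\psi\|_2^2=\mathcal G(\psi,\psi)$. Hence $\|R^N-X^N(\psi)\|\to0$. Inserting this and (10) in (11) proves the lemma. $\square$

4.5. *General rates.* Let $\theta$ minimize $\langle\theta,c\theta\rangle$ over $\mathbf 1+\mathcal E$. Then $c\theta\perp\mathcal E$, and $\mu_c=\langle\theta,c\theta\rangle=\langle\omega^*,c\theta\rangle$. By Lemma 4,

$$c\theta-(\mu_c/\mu)\,\omega^*\in\mathcal C.\tag{12}$$

LEMMA 7. *Let $R_c^N=(1-N^2L_c)^{-1}X^N(\psi-\mu_c\Delta_Q\psi)$. Then*

$$\|R^N_c-X^N(\psi)\|\to0,\qquad N\|dR_c^N-\psi_N\otimes\theta\|\to0.$$

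PROOF. Let $\gamma$ be local with $d^*\gamma=0$. The sum of its translates with weights $\psi_N$ is also annihilated by $d^*$. This sum differs from $\psi_N\otimes\gamma^\circ$ by a form of norm $O(N^{-2})$.

By density, $N^2\langle\!\langle\psi_N\otimes\zeta,dF\rangle\!\rangle\to0$ for every $\zeta\in\mathcal C$, uniformly over $\|F\|_{(N)}\le1$. Together with (12) and Lemma 6, this gives, with the same uniformity,

$$N^2\langle\!\langle\psi_N\otimes c\theta,dF\rangle\!\rangle+\mu_c\,\nu[X^N(\Delta_Q\psi)F]\to0.\tag{13}$$

Fix $\delta>0$, and choose a local function $G$ with $\|\theta-\mathbf 1-\nabla_0\Gamma_G\|<\delta$. Let

$$Y=X^N(\psi)+\sum_x\psi_N(x)\tau_xG.$$

By the ergodic theorem, $\|Y-X^N(\psi)\|\to0$. Since $\psi$ is smooth, $\limsup N\|dY-\psi_N\otimes\theta\|\le C\delta$. The difference $Z=R^N_c-Y$ satisfies

$$\nu[ZF]+N^2\langle\!\langle c\,dZ,dF\rangle\!\rangle=\nu\big[(X^N(\psi)-Y)F\big]-\mu_c\nu[X^N(\Delta_Q\psi)F]-N^2\langle\!\langle c\,dY,dF\rangle\!\rangle.$$

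By (13), the right-hand side is at most $(C\delta+o(1))\|F\|_{(N)}$. Taking $F=Z$ gives $\limsup\|Z\|_{(N)}\le C\delta$, and $\delta$ is arbitrary. $\square$

4.6. *The limit process.* We let time run over $\mathbb R$; martingales are understood through their increments.

For a form $\xi$, let $M^N_t(\xi)$ be the compensated sum over the flips up to time $N^2t$, where $h\to h+\delta_x$ contributes $\xi_x(h)$ and the reverse flip contributes $-\xi_x(h)$. This is a martingale with second moment $2N^2|t|\langle\!\langle\xi,c\xi\rangle\!\rangle$. The Dynkin martingale of a function $F$ in the domain of $L_c$ is $M^N(dF)$.

Apply this to $R_c^N$. By Lemma 7, for each $t$,

$$X_t^N(\psi)-X_0^N(\psi)-\mu_c\int_0^tX_r^N(\Delta_Q\psi)\,dr-M^N_t(\psi_N\otimes\theta)\to0\quad\text{in }L^2.\tag{14}$$

If $\zeta$ is local, $M^N(\psi_N\otimes\zeta)$ has jumps of size $O(N^{-2})$. By the spatial ergodic theorem, its bracket converges in $L^1$ to $2t\langle\zeta,c\zeta\rangle\|\psi\|_2^2$. Approximate $\theta$ by local functions, and use Doob's inequality and the martingale central limit theorem. It follows that the processes $M^N(\psi_N\otimes\theta)$ converge jointly to Brownian motions $\mathcal W_t(\psi)$, with covariance $2\mu_c\int\psi\psi'$ per unit time.

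By reversibility, on a bounded time interval the increments of $X^N(\psi)$ are half the difference of the increments of a forward and a backward martingale. Both have jumps of size $O(N^{-2})$ and brackets with bounded derivative. Hence $X^N(\psi)$ is tight, with continuous limit points.

Choose a countable family in $\mathcal D_0$ that contains $\psi_1,\dots,\psi_n$, is stable under $\Delta_Q$ and rational linear combinations, and is dense for the norm with square $\mathcal G(\psi,\psi)+\mathcal G(\Delta_Q\psi,\Delta_Q\psi)$. Take a joint limit point $(X,\mathcal W)$ indexed by this family. By (P4) and (14),

$$E[X_t(\psi)^2]\le\mathcal G(\psi,\psi),\qquad dX_t(\psi)=\mu_cX_t(\Delta_Q\psi)\,dt+d\mathcal W_t(\psi).$$

By continuity in $L^2$, these relations extend to all Schwartz functions of integral zero. With $\psi^t=e^{t\mu_c\Delta_Q}\psi$, Duhamel's formula gives

$$X_t(\psi)=X_{-S}(\psi^{t+S})+\int_{-S}^td\mathcal W_r(\psi^{t-r}).$$

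The first term has second moment at most $\mathcal G(\psi^{t+S},\psi^{t+S})$, which tends to zero as $S\to\infty$. Thus $X_t(\psi)=\int_{-\infty}^td\mathcal W_r(\psi^{t-r})$. This process is Gaussian with covariance (1), which proves Theorem 1. $\square$

**5. Proof of Lemma 2.** Put $B=\sum_zB_z$. The quadratic form of $H(0)$ is

$$\sum_{y\text{ far from }0}\|\nabla_y\zeta\|^2+2\|\zeta\|^2-\langle\zeta,B\zeta\rangle.$$

It is nonnegative, and it does not increase when $\zeta$ is replaced by $|\zeta|$. So if a real function belongs to the kernel, its positive and negative parts do too. It is therefore enough to prove that a nonzero element $g\ge0$ of the kernel is positive almost everywhere on $\{U_0=1\}$. Indeed, every real element of the kernel then has a strict sign or vanishes, and no two nonzero ones can be orthogonal.

For pairs $(h,x)$ with $U_x(h)=1$, define $I(h,x)=1\{g(\tau_xh)>0\}$.

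LEMMA 8. *Almost surely, $I$ is unchanged by each of the following moves, whenever both pairs are allowed:*

(i) *$(h,x)\to(h\pm\delta_y,x)$, with $y$ far from $x$;*

(ii) *$(h,x)\to(h+\delta_x,y)$, with $y\sim x$.*

PROOF. Test $(A_0+2)g=Bg$ against $\chi=(1-g/\varepsilon)^+$, which belongs to the form domain of $A_0$. Since $\chi$ is a nonincreasing function of $g$, each term $\langle\nabla_y\chi,\nabla_yg\rangle$ is nonpositive. Hence

$$\langle\chi,Bg\rangle+\sum_{y\text{ far}}|\langle\nabla_y\chi,\nabla_yg\rangle|=2\langle\chi,g\rangle\le2\varepsilon.$$

As $\varepsilon\to0$, $\chi$ converges boundedly to $1\{g=0\}$. We conclude that no far flip joins $\{g=0\}$ to $\{g>0\}$, and that $Bg=0$ on $\{g=0\}$. The terms of $B$ are the moves (ii) and their inverses. Translation invariance gives the statement for every $x$. $\square$

Let $[h]$ be the set of height functions that agree with $h$ outside a finite set. Define $s^i\in\mathbb R^2$ by $s^i\cdot e_j=\delta_{ij}-1/3$, and let $\kappa(y)=\max_is^i\cdot y$. Maxima and minima of height functions are height functions, so $\kappa$ is one. Call $(x,n)$ *admissible* if $n+(x_1+x_2)/3\in\mathbb Z$.

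LEMMA 9. (i) *Two height functions that differ on a finite set are joined by flips at sites of that set.*

(ii) *For almost every $h$, every admissible $(x,n)$ and every finite set $\Lambda$, some element of $[h]$ equals $n+\kappa(\cdot-x)$ on $\Lambda$.*

PROOF. For (i), passing through the maximum of the two functions, we may assume $h'\le h''$. Among the sites where they differ, let $x$ minimize $h'$. Suppose that $\eta_i(x)=0$ in $h'$ for some $i$. Then $h'(x+e_i)=h'(x)-1/3$, so $h''(x+e_i)=h'(x+e_i)$. This forces $h''(x)\le h'(x)$, a contradiction. Hence $x$ can be raised, and we iterate.

For (ii), the ergodic theorem along rational directions and the Lipschitz property give $h(y)=s\cdot y+o(|y|)$ almost surely. Since $s=\sum p_is^i$ with all $p_i>0$, both $\kappa(y)-s\cdot y$ and $\kappa(-y)+s\cdot y$ are bounded below by a positive multiple of $|y|$. For a large integer $M$, the height function

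$$y\mapsto\min\big\{n+\kappa(y-x),\ \max\{h(y),\,n+M-\kappa(x-y)\}\big\}$$

therefore has the required values on $\Lambda$ and equals $h$ outside a finite set. $\square$

We now finish the proof. Flips preserve null sets. By Lemma 9(i), for almost every $h$ the conclusion of Lemma 8 holds at every element of $[h]$. Fix such an $h$ for which Lemma 9(ii) also holds.

Let $(x,n)$ be admissible. There are elements $h'\in[h]$ with $h'(x)=n$ and $U_x(h')=1$, by Lemma 9(ii), because $\kappa(e_j)=2/3$. All of them agree at $x$ and at its six neighbors. By Lemma 9(i), they are joined by flips far from $x$. So $I(h',x)$ takes the same value for all of them, and we call it $J(x,n)$.

Choose $h'$ equal to $n+\kappa(\cdot-x)$ on a large ball around $x$. We have $\kappa(-e_i)=1/3$ and $\kappa(e_j-e_i)=1$ for $j\ne i$. Hence each site $x-e_i$ can be raised in $h'+\delta_x$. By Lemma 8(ii),

$$J(x,n)=J(x-e_i,n+\tfrac13),\qquad i=1,2,3.$$

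The three vectors $(-e_i,1/3)$ generate the group of admissible pairs, so $J$ is constant.

This constant is a translation invariant function of the tiling. By ergodicity it is almost surely $0$ or almost surely $1$. On $\{U_0=1\}$ it equals $1\{g>0\}$, and $g\ne0$. Therefore $g>0$ almost everywhere on $\{U_0=1\}$. $\square$
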